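\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\msb}{top}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Short products and the logarithmic barrier\\ in multiparty communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that products over large finite rings and matrix groups become easy in the number-on-forehead model once the number of parties is a large enough multiple of $\log n$, where $n$ is the length of an input. For example, for every fixed $t$, we give a deterministic protocol in which $O(\log n)$ parties distinguish any two values of an interleaved product of $t$-tuples over $\SL(2,q)$ with $O(\log n\log\log n)$ bits. Gowers and Viola conjectured that interleaved products over simple groups stay hard beyond logarithmically many parties. The protocol disproves this for large groups and fixed $t$. The case of long products remains open.

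The same method shows that the $\log n$ barrier, which has limited lower bounds in this model since the work of Babai, Nisan and Szegedy, is a natural proofs barrier. Assume that Ring-LWE is subexponentially hard. Then for every $\eps>0$ there is $C$ such that no natural proof gives a lower bound of $n^\eps$ for $C\log n$ parties, even for deterministic protocols in the worst case. This is tight up to the value of $C$, since the box-norm method is natural and gives such a bound for $(1-2\eps)\log n$ parties.
\end{abstract}

\section{Introduction and our results}

Let $R$ be a large finite ring whose elements take $n$ bits to write down, and let $x_1,\dots,x_k\in R$. In the \emph{number-on-forehead} model \cite{CFL83} there are $k$ parties, party $i$ sees every input except $x_i$, and the parties communicate by broadcasting bits. We ask how much they must communicate to learn one bit of the product $x_1\cdots x_k$. The answer bears on the main open problem about this model, which is to prove a strong lower bound for a polynomial-time computable function when $k$ exceeds $\log n$. (Logarithms are to base $2$.)

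The familiar case is $R=\F_2^n$, where the bit to be computed is the sum of the coordinates. This is the generalized inner product. Babai, Nisan and Szegedy \cite{BNS92} proved that it needs $n/2^{O(k)}$ bits, and Grolmusz \cite{Gro94} showed that $O(\log^2n)$ bits suffice for $k\ge\log n$. His protocol relies on the ring being a product of very small pieces.

Now let $R$ be the field $\F_{2^n}$, and let the bit be the trace. The box-norm method gives a lower bound of about $n/2^k$; see \cite{BHK01,FG13} and \S\ref{s-misc}. This time it is not clear that anything happens at $k\approx\log n$ other than the failure of the method. Grolmusz's protocol has been greatly generalized \cite{BGKL03,ACFN15,CS14,Ham17}, but the versions for large alphabets need more parties than there are letters, and here there are $2^n$ letters. We show that $O(\log n)$ parties suffice all the same.

\begin{notation}
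A \emph{monogenic ring} is a ring $\Z[X]/(p,\phi)$, where $p\ge2$ is an integer, not necessarily prime, and $\phi$ is a monic non-constant polynomial. We write $\T=\mathbb R/\Z$. A \emph{character} of a ring is a homomorphism from its additive group to $\T$. For $\theta\in\T$ we denote by $\|\theta\|$ its distance from $0$, and we set $\msb(\theta)=0$ if $\theta\in[0,1/2)$ and $\msb(\theta)=1$ otherwise.
\end{notation}

\begin{theorem}\label{t-ring}
For every $\eps>0$ there is $C$ such that the following holds for all large $n$. Let $R$ be a monogenic ring with at most $2^n$ elements, let $\xi$ be a character of $R$, and let $k\ge C\log n$. Then $\msb(\xi(x_1\cdots x_k))$ can be computed

(1) by a deterministic $k$-party protocol with at most $n^\eps$ bits, and

(2) by a public-coin $k$-party protocol with error $1/3$ and at most $C\log^3n$ bits.
\end{theorem}

All finite fields and all rings $\Z/p\Z$ are monogenic. So the theorem covers the trace of a product in $\F_{2^n}$, and any prescribed binary digit of a product of integers. It also covers the rings used in lattice cryptography, and in \S\ref{s-intro-natural} this will explain why the known lower bounds stop at $\log n$ parties.

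\paragraph{Interleaved products.}
One might hope to escape such protocols by giving up commutativity. Let $G$ be a finite group, and put a tuple $x_i=(a_{i1},\dots,a_{it})\in G^t$ on the forehead of party $i$. The \emph{interleaved product} is
\[x_1\bullet\dots\bullet x_k=\prod_{j=1}^t a_{1j}a_{2j}\cdots a_{kj}.\]
In a problem of Miles and Viola \cite{MV13}, this product is promised to be one of two given elements, and the parties must tell which. For $G=\SL(2,q)$, Gowers and Viola \cite{GV19} proved a lower bound of $\Omega(t\log|G|)$ for each fixed $k$, provided that $t$ exceeds a constant depending on $k$. Derksen, Lee and Viola \cite{DLV24} sharpened this to $(t\log|G|)/c^k$ for $t\ge c^k$, where $c$ is an absolute constant.

Gowers and Viola conjectured that, over every non-abelian simple group, the problem is still hard when the number of parties is more than logarithmic in the input length. Both papers remark on the lack of non-trivial protocols. We give one.

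\begin{theorem}\label{t-group}
There is a constant $C$ such that the following holds. Let $d\ge2$, let $G$ be a subgroup of $\GL(d,q)$, and suppose that
\[k\ge K:=C\,d^{6t}\,(t\log d+\log\log q).\]

(1) For any distinct $g,h\in G$, a deterministic protocol with $O(K\log K)$ bits distinguishes $x_1\bullet\dots\bullet x_k=g$ from $x_1\bullet\dots\bullet x_k=h$.

(2) For any $g\in G$, a public-coin protocol with error $1/3$ and $O(K\log K)$ bits decides, with no promise, whether $x_1\bullet\dots\bullet x_k=g$.
\end{theorem}

Take $G=\SL(2,q)$, fix $t$ as large as desired, and let $q\to\infty$. Each forehead carries $n=\Theta(\log q)$ bits. The theorem says that $O(\log n)$ parties, or any larger number, solve the problem with $O(\log n\log\log n)$ bits. Since $\SL(2,q)$ is simple for even $q\ge4$, the conjecture is false in this regime, by an exponential margin. The same holds for all simple groups of Lie type of bounded rank, because they have faithful representations of bounded dimension over fields of size $|G|^{O(1)}$. We can also let $t$ grow slowly: for $t=o(\log n)$, both the number of parties and the communication are $n^{o(1)}$.

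Our $K$ is exponential in $t$, and we do not settle the conjecture for long products, in particular for groups of constant size. (See \S\ref{s-misc} for a modest saving in that case.) Nor do we rule out the candidate of Raz \cite{Raz00}, which multiplies matrices of large dimension.

\paragraph{Representations of low degree.}
Both theorems come from a statement about arbitrary multilinear forms. We measure degree by counting parties.

\begin{definition}
A function from $X_1\times\dots\times X_k$ to an abelian group has \emph{degree at most $\Delta$} if it is a sum of functions each of which depends on at most $\Delta$ of the $k$ arguments.
\end{definition}

For ring-valued functions, the degree of a product is at most the sum of the degrees. If the degree is less than $k$, then every summand is known to some party, and this gives a protocol \cite{HG91}. A non-zero multilinear form in $k$ arguments has degree exactly $k$. However, the degree drops by a constant factor once the first party has given a short hint.

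\begin{theorem}\label{t-forms}
There is a constant $C_0$ such that the following holds. Let $n\ge2$, $1\le w\le n$, $0<\delta\le1$ and $C_0\delta^{-3}\log n\le k\le n$. Let $R$ be a monogenic ring with at most $2^n$ elements, let $\xi$ be a character of $R$, and let $F:(R^w)^k\to R$ be an $R$-multilinear form. Then there are functions $P_1,\dots,P_{n^3}:(R^w)^k\to\T$, of degree at most
\[(1-1/w+\delta)k,\]
such that for every $x_2,\dots,x_k$ there is an index $j$ with
\[\|P_j(x)-\xi(F(x))\|\le2^{-2n}\qquad\text{for all }x_1.\]
\end{theorem}

We shall reduce this to a special case, the product of non-zero residues modulo a small prime. The special case is probabilistic.

\begin{definition}
A random function $P$ \emph{represents} $f$ with \emph{failure probability} $\eta$ if, for every fixed $x_2,\dots,x_k$, with probability at least $1-\eta$ we have $P(x)=f(x)$ for all $x_1$.
\end{definition}

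\begin{theorem}\label{t-prime}
Let $0<\delta\le1$, and let $m$ be a prime with $6000\,\delta^{-3}\log m\le k<m$. The function $x\mapsto x_1\cdots x_k$ from $(\F_m^*)^k$ to $\F_m$ is represented, with failure probability $\exp(-\delta^2k/200)$, by a random function of degree at most $\delta k$.
\end{theorem}

Over a small alphabet, a symmetric function has low probabilistic degree: the letter counts are concentrated, and one can interpolate on their likely values (see for example \cite{AW15}). In Theorem \ref{t-prime} the alphabet may be exponentially large in $k$, and then that argument does not apply. We first shrink the alphabet to size $O(\delta^{-1}\log m)$, by treating the binary digits of each input as the coefficients of a linear form and interpolating the product of these forms with multiplicities.

\subsection{Natural proofs}\label{s-intro-natural}

Razborov and Rudich \cite{RR97} observed that most lower-bound arguments supply an efficient test which certifies the hardness of a random function. In our model their notion reads as follows. Note that a function on $(\zo^n)^k$ has a truth table of length $2^{nk}$.

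\begin{definition}
Let $k=k(n)$. A \emph{natural proof} against a class of $k$-party protocols is a family of sets $\mathcal P_n$ of functions $(\zo^n)^k\to\zo$, defined for infinitely many $n$, such that

(i) membership in $\mathcal P_n$ is decided from the truth table by a circuit of size $2^{O(nk)}$,

(ii) $\mathcal P_n$ contains a fraction at least $2^{-O(nk)}$ of all functions, and

(iii) no function in $\mathcal P_n$ has a protocol in the class.
\end{definition}

Having small box norm is such a property. As we recall in \S\ref{s-misc}, it is a natural proof against protocols with $n^\eps$ bits whenever $k\le(1-2\eps)\log n$. We show that no natural proof reaches more than a constant factor further. As in \cite{RR97}, a cryptographic assumption is used. Ours is that the Ring-LWE problem of Lyubashevsky, Peikert and Regev \cite{LPR13}, with a short secret and a subexponential modulus, is subexponentially hard.

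\begin{assumption}[Subexponential Ring-LWE]\label{a-rlwe}
There is $\kappa>0$ such that for every large power of two $N$ there exist an integer $p$ with $2^{N^\kappa}\le p\le2^N$, and a distribution $\chi$ on the integer polynomials of degree less than $N$ with coefficients in $[-N^2,N^2]$, having the following property. Let $R=\Z[X]/(p,X^N+1)$ and $Q\le2^{N^\kappa}$. Choose $a_1,\dots,a_Q$ uniformly from $R$ and $s,e_1,\dots,e_Q$ from $\chi$, all independently. Then no circuit of size $2^{N^\kappa}$ distinguishes $(a_i,a_is+e_i)_{i\le Q}$ from a uniform element of $R^{2Q}$ with advantage more than $2^{-N^\kappa}$.
\end{assumption}

The usual choice for $\chi$ is a truncated discrete Gaussian.

\begin{theorem}\label{t-natural}
Suppose that Assumption \ref{a-rlwe} holds. For every $\eps>0$ there is $C$ such that, if $C\log n\le k\le n$, then

(1) there is no natural proof against deterministic $k$-party protocols with $n^\eps$ bits, and

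(2) there is no natural proof against public-coin $k$-party protocols with error $1/3$ and $C\log^3n$ bits.
\end{theorem}

The reason is that Theorem \ref{t-ring} applies to the pseudorandom function of Banerjee, Peikert and Rosen \cite{BPR12}, which is a rounded product in a monogenic ring.

The closest earlier barrier that we know of goes through circuits. Functions in $\mathrm{ACC}^0$ have efficient protocols for polylogarithmically many parties \cite{HG91,BT94}, so a sufficiently secure pseudorandom function in $\mathrm{ACC}^0$ rules out natural proofs for that many parties. Boneh et al.\ \cite{BIPSW18} proposed a candidate, whose security is a conjecture of its own. Theorem \ref{t-natural} rests on a standard assumption, and it applies to $O(\log n)$ parties, which is where the known proofs stop. It is the only conditional theorem in this paper.

\paragraph{Organization.}
In \S\ref{s-reduction} we deduce Theorem \ref{t-forms} from Theorem \ref{t-prime}. In \S\ref{s-protocols} we turn Theorem \ref{t-forms} into protocols, proving Theorems \ref{t-group} and \ref{t-ring}. Theorem \ref{t-natural} is proved in \S\ref{s-natural}, and Theorem \ref{t-prime} in \S\ref{s-prime}. In \S\ref{s-misc} we recall the matching lower bounds and comment on long products.

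\section{Reducing Theorem \ref{t-forms} to Theorem \ref{t-prime}}\label{s-reduction}

The reduction has two steps. The first passes from a single product to an arbitrary multilinear form. A form can have $w^k$ monomials, far too many for a union bound. But each of them is one of just $w$ products, multiplied by a function that ignores many arguments.

\begin{lemma}\label{l-forms-prime}
Let $\delta,k,m$ be as in Theorem \ref{t-prime}, and let $F:(\F_m^w)^k\to\F_m$ be multilinear. The restriction of $F$ to $((\F_m^*)^w)^k$ is represented, with failure probability $w\exp(-\delta^2k/200)$, by a random function of degree at most $(1-1/w+\delta)k$.
\end{lemma}

\begin{proof}
Write $x_i=(x_{i,1},\dots,x_{i,w})$, and for $1\le v\le w$ let $\Lambda_v(x)=\prod_ix_{i,v}$. Given a monomial $\prod_ix_{i,v_i}$, choose a value $v$ that occurs at least $k/w$ times among $v_1,\dots,v_k$. Then
\[\prod_ix_{i,v_i}=\Lambda_v(x)\prod_{i:\,v_i\ne v}\frac{x_{i,v_i}}{x_{i,v}},\]
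and the last product depends on at most $(1-1/w)k$ arguments. Collecting monomials, we obtain $F=\sum_{v=1}^w\Lambda_vH_v$, where each $H_v$ has degree at most $(1-1/w)k$. Now replace each $\Lambda_v$ by the random function from Theorem \ref{t-prime}, and take a union bound over $v$.
\end{proof}

The second step passes from a large ring to small primes. It combines Kronecker substitution with the form of Chinese remaindering that is used in threshold circuits for arithmetic, as in \cite{HAB02}.

\begin{lemma}\label{l-crt}
Let $n$ be sufficiently large, let $k,w\le n$, and let $R,\xi,F$ be as in Theorem \ref{t-forms}. Put $J=5n^4$. For $1\le j\le J$ there are a prime $m_j\in(J,n^5]$, a map $\pi_j:R\to\F_{m_j}^*$, a multilinear form $F_j:(\F_{m_j}^w)^k\to\F_{m_j}$ and a character $\xi_j$ of $\F_{m_j}$ such that for every $x$,
\[\Big\|\xi(F(x))-\sum_{j=1}^J\xi_j(F_j(\pi_jx))\Big\|\le2^{-2n}.\]
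Here $\pi_j$ is applied to each of the $kw$ entries of $x$.
\end{lemma}

\begin{proof}
Let $R=\Z[X]/(p,\phi)$ and $\ell=\deg\phi$. Since $p^\ell\le2^n$, we have $\ell\le n$, and $p$ has at most $n$ prime factors. By Chebyshev's estimate we can choose distinct primes $m_1,\dots,m_J\in(J,n^5]$ that do not divide $p$. Let $B=2^{4n^2}$.

We first lift to $\Z[X]$. Each $y\in R$ has a representative $y_0$ of degree less than $\ell$ with coefficients in $[0,p)$. For each $j$, at most one $u\in\{0,\dots,J\}$ makes $y_0(B)+pu$ divisible by $m_j$. So we may fix a $u$ in this range for which $\hat y:=y_0+pu$ satisfies
\[\pi_j(y):=\hat y(B)\bmod m_j\ne0\qquad\text{for all }j.\]
The polynomial $\hat y$ still represents $y$. Its coefficients are non-negative, with sum at most $p(\ell+J)\le2^{2n}$.

Lift the entries of $x$ and the coefficients of $F$ in this way, and evaluate the lifted form in $\Z[X]$. The result is a polynomial $h=\sum_ih_iX^i$ that represents $F(x)$. Its degree is at most $(k+1)(\ell-1)<n^2$, and its coefficients are non-negative, with sum at most $w^k2^{2n(k+1)}\le2^{3n^2}$. Let $V=h(B)$. Then $0\le V\le B^{n^2}=2^{4n^4}$. Moreover,
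\[V\bmod m_j=F_j(\pi_jx),\]
where $F_j$ is obtained by applying $\pi_j$ to the coefficients of $F$.

Next we read off the character from $V$. Let $\theta_i\in[0,1)$ represent $\xi(X^i)$, and define
\[\alpha=\sum_{0\le i<n^2}\lfloor B\theta_i\rfloor B^{-i-1}.\]
For $i<n^2$, the fractional part of $\alpha B^i$ has the same first base-$B$ digit as $\theta_i$. Hence $\|\alpha B^i-\theta_i\|\le1/B$. As $\xi(F(x))=\sum_ih_i\theta_i$ in $\T$, we get
\[\|\xi(F(x))-\alpha V\|\le2^{3n^2}/B=2^{-n^2}.\]

Finally, let $M=m_1\cdots m_J\ge2^{5n^4}$ and $a=\lfloor\alpha M\rfloor$. Then $|\alpha V-aV/M|\le V/M\le2^{-n^4}$. By the Chinese remainder theorem there are integers $c_j$, independent of $x$, with $a/M\equiv\sum_jc_j/m_j\pmod1$. Setting $\xi_j(z)=c_jz/m_j$, we have $aV/M=\sum_j\xi_j(F_j(\pi_jx))$ in $\T$. The two errors add up to at most $2^{-2n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-forms} assuming Theorem \ref{t-prime}]
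The hypotheses imply that $n\ge C_0$, so Lemma \ref{l-crt} applies if $C_0$ is large. We have $k<m_j\le n^5$, so if $C_0\ge30000$ then Lemma \ref{l-forms-prime} applies to each $F_j$. Let $Q_j$ be the resulting random function, and put
\[P(x)=\sum_{j=1}^J\xi_j(Q_j(\pi_jx)).\]
Each $\xi_j$ is additive and each $\pi_j$ acts on the arguments separately, so $P$ has degree at most $(1-1/w+\delta)k$. It represents $\sum_j\xi_j(F_j(\pi_jx))$ with failure probability
\[Jw\exp(-\delta^2k/200)\le5n^5\exp(-150\log n)\le1/2.\]

As in Newman's theorem \cite{New91}, take $n^3$ independent samples of $P$. For a given $(x_2,\dots,x_k)$, the probability that they all fail is at most $2^{-n^3}$. There are at most $2^{nw(k-1)}<2^{n^3}$ such tuples, so some choice of the samples works for all of them.
\end{proof}

\section{Communication protocols}\label{s-protocols}

Suppose that $f=\sum_Sf_S$, where $S$ ranges over proper subsets of $\{1,\dots,k\}$ and $f_S$ depends only on the arguments in $S$. Assign each $S$ to a party outside $S$. We call the sum of the terms assigned to party $i$ its \emph{share} of $f$. Each party knows its own share, and the shares add up to $f(x)$.

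We shall often use only the first $k_0$ of the $k$ parties. They all see $x_{k_0+1},\dots,x_k$, so they can substitute these values into a multilinear form and work with the resulting form in $k_0$ arguments. In the protocols below, the order of speaking, the lengths of the messages and the rule for reading the output from the transcript do not depend on the form. So this is legitimate.

\begin{lemma}\label{l-approx}
There is a constant $C$ such that the following holds. Let $R$ be a monogenic ring, $\xi$ a character of $R$, and $F:(R^w)^k\to R$ a multilinear form. If $k\ge K:=Cw^3\log(2w\log|R|)$, then a deterministic protocol with $O(K\log K)$ bits computes $\xi(F(x))$ to within $1/10$.
\end{lemma}

\begin{proof}
Let $n=\lceil2w\log|R|\rceil^c$ and $k_0=\lceil8C_0w^3\log n\rceil$. If $c$ is a large enough absolute integer constant, then $k_0\le n$. If $C$ is then large enough, $k_0\le K$. We use $k_0$ parties and apply Theorem \ref{t-forms} with $\delta=1/(2w)$. The functions $P_j$ have degree less than $k_0$.

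Party $1$ sees $x_2,\dots,x_{k_0}$, so it can announce a valid index $j$, using $O(\log n)$ bits. Each party then announces its share of $P_j$ to within $1/(20k_0)$, using $O(\log k_0)$ bits. The sum of the announced values is within $1/20+2^{-2n}\le1/10$ of $\xi(F(x))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-group}]
Let $\lambda$ be an $\F_q$-linear functional on $d\times d$ matrices. Then $\lambda(x_1\bullet\dots\bullet x_k)$ is linear in each of the $kt$ matrices $a_{ij}$. It is therefore a multilinear form in the $k$ vectors
\[a_{i1}\otimes\dots\otimes a_{it}\in\F_q^w,\qquad w=d^{2t},\]
the $i$th of which depends only on $x_i$. Fix a non-zero character $\xi$ of $\F_q$. By Lemma \ref{l-approx}, the parties can compute $\xi(\lambda(x_1\bullet\dots\bullet x_k))$ to within $1/10$ with $O(K\log K)$ bits.

Let $p$ be the characteristic. If $h\ne g$ and $\lambda$ is uniformly random, then $\xi(\lambda(h-g))$ is uniform over the multiples of $1/p$ in $\T$. Hence
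\[\|\xi(\lambda(h))-\xi(\lambda(g))\|\ge1/4\]
with probability at least $\lfloor p/2\rfloor/p\ge1/3$. For (1), use one $\lambda$ with this property. For (2), use three independent random choices of $\lambda$, and accept if each estimate is within $1/10$ of $\xi(\lambda(g))$. The error probability is at most $(2/3)^3<1/3$.
\end{proof}

\subsection{Exact comparison}

An estimate of $\theta$ does not determine $\msb(\theta)$ when $\theta$ is close to $0$ or $1/2$. To prove Theorem \ref{t-ring} we use the fact that for $w=1$ the degree in Theorem \ref{t-forms} is only $\delta k$. This leaves room to square the function several times.

\begin{definition}
A \emph{$(\Delta,b)$-sum} is an expression $f=\sum_{|S|\le\Delta}f_S$, where $f_S$ is integer-valued and depends only on the arguments in $S$, and where the \emph{weight} $\sum_S\max|f_S|$ is at most $2^b$.
\end{definition}

If $\Delta<k$, then by announcing their shares modulo $2^u$ the parties learn $f(x)\bmod2^u$ with $ku$ bits. In particular they can learn $f(x)$ with $O(kb)$ bits, when $b\ge1$. The next lemma tests for zero more cheaply. It adapts the constructions of Behrend \cite{Beh46} and Rankin \cite{Ran61}, which underlie protocols for the Exactly-$N$ problem \cite{CFL83,HPSSS24}.

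\begin{lemma}\label{l-zero}
Let $r\ge1$ be an integer, $b\ge2$ and $2^r\Delta<k$. For any $(\Delta,b)$-sum $f$, a deterministic protocol with $O(rk^2b^{1/r})$ bits decides whether $f(x)=0$.
\end{lemma}

\begin{proof}
Let $T=2\lceil b^{1/r}\rceil\ge4$. We describe a round of $O(Tk^2)$ bits that replaces a $(\Delta',b')$-sum $f$, where $\Delta'<k$, by a $(2\Delta',b'')$-sum $f'$, where
\[b''=2b'/T+4k+16+\log T.\]
On the actual input $x$, we shall have $f'(x)=0$ if and only if $f(x)=0$.

Let $B=2^{\lceil b'/T\rceil+k+3}$. Expand each $|f_S|$ in base $B$, and attach the sign of $f_S$ to the digits. Summing over $S$ gives
\[f=\sum_{j=0}^{T-1}g_jB^j,\]
where each $g_j$ has degree at most $\Delta'$ and weight at most $2^kB$. The parties compute each $g_j(x)$ modulo $2^{k+3}$. They set $c_0=c_T=0$, and for $0<j<T$ they let $c_j$ be the integer in $[-2^{k+2},2^{k+2})$ that is congruent to $-g_j(x)$. Treating the $c_j$ as constants, define
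\[f'=\sum_{j=0}^{T-1}(g_j+c_j-Bc_{j+1})^2.\]
Its degree is at most $2\Delta'$, and its weight is at most $T(2^{k+4}B)^2\le2^{b''}$.

If $f'(x)=0$, then $f(x)=\sum_j(Bc_{j+1}-c_j)B^j=0$. Conversely, suppose that $f(x)=0$. Then the carries $c_j^*=B^{-j}\sum_{i<j}g_i(x)B^i$ are integers, and they satisfy
\[c_0^*=c_T^*=0,\qquad|c_j^*|\le2^{k+1},\qquad g_j(x)+c_j^*=Bc_{j+1}^*.\]
Since $2^{k+3}$ divides $B$, these conditions force $c_j^*=c_j$. So $f'(x)=0$.

After $r$ rounds the degree is still less than $k$, and the logarithm of the weight is at most $b(2/T)^r+2(4k+16+\log T)=O(k+\log T)$. The parties compute this last sum outright.
\end{proof}

We pass from zero tests to comparisons by binary search, as in Nisan's protocol for threshold gates \cite{Nis93}.

\begin{lemma}\label{l-sign}
Let $r\ge1$ and $b\ge k\ge2$ be integers, and let $2^r\Delta<k$. For any $(\Delta,b)$-sum $f$, the parties can decide whether $f(x)\ge0$ deterministically with $O(rk^2b^{1/r}\log b)$ bits. With public coins and error $1/3$, they can do so with $O(k(k+\log b)\log b)$ bits.
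\end{lemma}

\begin{proof}
For $0\le j\le b$ let $f^{[j]}=\sum_S\lfloor f_S/2^j\rfloor$, so that $|f^{[j]}-f/2^j|<2^k$. Call $j$ \emph{small} if $|f^{[j]}(x)|\le2^{k+1}$. To test this, the parties compute the integer $c\in[-2^{k+2},2^{k+2})$ that is congruent to $f^{[j]}(x)$ modulo $2^{k+3}$. They then check that $|c|\le2^{k+1}$, and that the $(\Delta,b+3)$-sum $f^{[j]}-c$ vanishes at $x$.

If $0$ is small, the test reveals $f(x)$. Otherwise, since $b$ is small, binary search finds after $O(\log b)$ tests an index $j$ such that $j$ is not small and $j+1$ is small. (No monotonicity is needed for this.) Then $|f(x)/2^{j+1}|<3\cdot2^k$, and so $|f^{[j]}(x)|<7\cdot2^k$. The parties recover $f^{[j]}(x)$ from its residue modulo $2^{k+4}$. As $j$ is not small, $f(x)$ has the same sign as $f^{[j]}(x)$.

For the deterministic bound we perform the zero tests by Lemma \ref{l-zero}. For the randomized bound we evaluate the sum modulo a prime chosen at random from the first $100b^2$ primes. This costs $O(k\log b)$ bits per test, and errs with probability at most $(b+3)/(100b^2)$. A union bound over the tests completes the proof.
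\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ring}]
Let $r=\lceil2/\eps\rceil$ and $\delta=2^{-r-1}$. We may assume that $k=\lceil C_0\delta^{-3}\log n\rceil$, by absorbing the remaining factors into $\xi$. Then $k\le n$ for large $n$. Write $R=\Z[X]/(p,\phi)$ and $\theta=\xi(x_1\cdots x_k)$. By Theorem \ref{t-forms} with $w=1$, party $1$ can use $O(\log n)$ bits to name a function $P=\sum_{|S|\le\delta k}P_S$ with $\|P(x)-\theta\|\le2^{-2n}$.

Regard each $P_S$ as taking values in $[0,1)$, let $U=2^{3n}$, and define
\[g=\lfloor U/(4p)\rfloor+\sum_S\lfloor UP_S\rfloor.\]
Then
\[\Big\|\frac{g(x)}U-\theta-\frac1{4p}\Big\|\le2^{-2n}+\frac{2^k+1}U<\frac1{4p},\]
because $p\le2^n$. Now $\theta$ is a multiple of $1/p$. So $\theta+1/(4p)$ is at distance at least $1/(4p)$ from both $0$ and $1/2$, and it has the same top bit as $\theta$. It follows that $\msb(\theta)$ is the parity of $\lfloor2g(x)/U\rfloor$.

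The weight of $g$ is at most $(2^k+1)U$, so each party can announce its share of $g$ to within $U/(8k)$ using $O(k)$ bits. This determines an integer $z$ with $|2g(x)/U-z|<1$. The number $\lfloor2g(x)/U\rfloor$ equals $z$ if $2g(x)-zU\ge0$, and $z-1$ otherwise. Since $2g-zU$ is a $(\delta k,5n)$-sum and $2^r\delta k<k$, Lemma \ref{l-sign} decides which case holds. The total cost is $O_\eps(n^{\eps/2}\log^3n)\le n^\eps$ deterministically, and $O_\eps(\log^3n)$ with public coins.
\end{proof}

\section{The natural proofs barrier}\label{s-natural}

In this section we prove Theorem \ref{t-natural}. Let $k\le n$ and $L=nk$. Let $N$ be the least power of two with $N^\kappa\ge n^3$, and take $p,\chi,R$ from Assumption \ref{a-rlwe}. For $v\in R$ let $\xi(v)=v_0/p$, where $v_0$ is the constant coefficient of the representative of $v$ of degree less than $N$. This is a character. Choose $a$ uniformly from $R$ and $s_1,\dots,s_L$ from $\chi$, independently, and define $f:\zo^L\to\zo$ by
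\begin{equation}\label{e-prf}
f(x)=\msb\Big(\xi\Big(a\prod_{i=1}^Ls_i^{x_i}\Big)\Big).
\end{equation}
This is one output bit of the ring-based function of \cite{BPR12}. The next lemma and its proof are theirs in substance. We include the proof because our distinguisher reads the whole truth table.

\begin{lemma}\label{l-prf}
Under Assumption \ref{a-rlwe}, circuits of size $2^{O(L)}$ distinguish the truth table of $f$ from a uniformly random one with advantage at most $2^{-\Omega(n^3)}$.
\end{lemma}

\begin{proof}
For $0\le j\le L$ we define a distribution $H_j$ on tables $(v_x)_{x\in\zo^L}$ with entries in $R$. Choose $v_y$ uniformly and independently for each string $y$ of length $j$. For $i=j+1,\dots,L$ and each $y$ of length $i-1$, put
\[v_{y0}=v_y,\qquad v_{y1}=v_ys_i+e_y,\]
where the $s_i$ and $e_y$ are independent samples from $\chi$. Note that $H_L$ is uniform.

Given $2^j$ pairs of elements of $R$, we can use them as the pairs $(v_{y0},v_{y1})$ with $|y|=j$, and complete the table by the rule above. Ring-LWE samples then produce $H_j$, while uniform pairs produce $H_{j+1}$. The randomness used in the completion can be fixed by averaging, after which the completion has a circuit of size $2^LN^{O(1)}=2^{O(L)}$. Since $L\le n^2$, Assumption \ref{a-rlwe} shows that circuits of size $2^{O(L)}$ distinguish $H_0$ from $H_L$ with advantage at most $L2^{-n^3}$.

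We couple $H_0$ with $f$ by using the same $s_i$, and taking $a$ as the value at the empty string. In $\Z[X]/(X^N+1)$, multiplication by $s_i$ increases the largest absolute value of a coefficient by a factor of at most $N^3$. By induction, $v_x-a\prod_is_i^{x_i}$ has a representative whose coefficients have absolute value at most
\[E=LN^{3L}=2^{O(n^2\log n)}.\]
Call a table \emph{bad} if some $\xi(v_x)$ is within $E/p$ of $0$ or $1/2$. If the table drawn from $H_0$ is not bad, then $f(x)=\msb(\xi(v_x))$ for every $x$.

Under $H_L$, the table is bad with probability at most $2^L(4E+2)/p=2^{-\Omega(n^3)}$. Badness is decided by a circuit of size $2^{O(L)}$, so its probability under $H_0$ is also $2^{-\Omega(n^3)}$. Finally, under $H_L$ the bits $\msb(\xi(v_x))$ are jointly within statistical distance $2^L/p$ of uniform. Adding these errors proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-natural}]
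Split the $L$ input bits into $k$ blocks of length $n$, one for each forehead. The product in \eqref{e-prf} is $y_1\cdots y_k$, where $y_i\in R$ depends only on block $i$ and the factor $a$ is included in $y_1$. The ring $R$ is monogenic, and $\log|R|\le N^2\le n^{7/\kappa}$ for large $n$. Apply Theorem \ref{t-ring} with $N^2$ in place of $n$ and $\eps\kappa/7$ in place of $\eps$. For a suitable $C$ and all $k\ge C\log n$, it shows that every function of the form \eqref{e-prf} has protocols of both kinds in the statement.

So if $(\mathcal P_n)$ is a natural proof against either kind, then $f\notin\mathcal P_n$ for every choice of $a,s_1,\dots,s_L$. On the other hand, a uniformly random function belongs to $\mathcal P_n$ with probability at least $2^{-O(n^2)}$. For large $n$, the circuit that decides $\mathcal P_n$ contradicts Lemma \ref{l-prf}.
\end{proof}

\section{Small primes: Proof of Theorem \ref{t-prime}}\label{s-prime}

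We need two facts about interpolation. The first is the Schwartz--Zippel lemma with multiplicities, due to Dvir, Kopparty, Saraf and Sudan. The \emph{multiplicity} of a non-zero polynomial $Q$ at a point $e$ is the least total degree of a monomial that occurs in $Q(e+Z)$.

\begin{lemma}[\cite{DKSS13}]\label{l-mult}
Let $Q$ be a non-zero polynomial of total degree at most $k$ in $\ell$ variables over a field, and let $S$ be a finite subset of the field. The multiplicities of $Q$ at the points of $S^\ell$ add up to at most $k|S|^{\ell-1}$.
\end{lemma}

The second is Newton interpolation on an $\ell_1$ ball. What matters is that the degree does not depend on the dimension.

\begin{lemma}\label{l-ball}
Let $D\ge0$ be an integer and $m>2D$ a prime. Every function from $\{u\in\Z^A:\|u\|_1\le D\}$ to $\F_m$ agrees with a polynomial over $\F_m$ of total degree at most $2D$.
\end{lemma}

\begin{proof}
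List the integers as $z_0,z_1,z_2,\ldots=0,1,-1,2,-2,\ldots$, and let $\iota(z)\le2|z|$ be the index of $z$ in the list. For $u$ in the ball define
\[b_u(Y)=\prod_{a=1}^A\ \prod_{j<\iota(u_a)}(Y_a-z_j).\]
This has degree $\sum_a\iota(u_a)\le2D$. We have $b_u(u)\ne0$, because $z_0,\dots,z_{2D}$ are distinct modulo $m$. Also, $b_u(u')=0$ unless $\iota(u'_a)\ge\iota(u_a)$ for every $a$. So if we order the ball by $\sum_a\iota(u_a)$, the matrix $(b_u(u'))$ is triangular with non-zero diagonal. Hence the $b_u$ span all functions on the ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-prime}]
Let $\ell=\lceil\log m\rceil$, $s=\lceil2/\delta\rceil$ and $A=s\ell$. Then
\begin{equation}\label{e-A}
2\le A\le6\delta^{-1}\log m\le\delta^2k/1000<m.
\end{equation}
Let $S=\{1,\dots,s\}$, which we may regard as a subset of $\F_m$.

\medskip\noindent\emph{Shrinking the alphabet.}
Identify $\F_m^*$ with $\{1,\dots,m-1\}$. If $y$ has binary digits $y^{(0)},\dots,y^{(\ell-1)}$, define the linear form
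\[L_y(Z)=\sum_{j=0}^{\ell-1}y^{(j)}Z_j.\]
We have $L_y(1,2,\dots,2^{\ell-1})=y$. For $e\in S^\ell$, the integer $L_y(e)$ lies in $\{1,\dots,A\}$, and so it is non-zero modulo $m$.

Consider the space of polynomials $Q\in\F_m[Z_0,\dots,Z_{\ell-1}]$ of total degree at most $k$. Write $Q_{e,\mu}$ for the coefficient of the monomial $Z^\mu$ in $Q(e+Z)$. If $Q_{e,\mu}=0$ for all $e\in S^\ell$ and all $|\mu|\le k/s$, then $Q=0$ by Lemma \ref{l-mult}. These coefficients therefore span the dual space. In particular there are constants $c_{e,\mu}\in\F_m$ such that for every $Q$ in the space,
\begin{equation}\label{e-hermite}
Q(1,2,\dots,2^{\ell-1})=\sum_{e\in S^\ell}\ \sum_{|\mu|\le k/s}c_{e,\mu}Q_{e,\mu}.
\end{equation}

Given $y=(y_1,\dots,y_k)\in(\F_m^*)^k$, we apply this to $Q=\prod_iL_{y_i}$. We have
\[Q(e+Z)=\Pi_e(y)\prod_{i=1}^k\Big(1+\frac{L_{y_i}(Z)}{L_{y_i}(e)}\Big),\qquad\text{where}\quad\Pi_e(y)=\prod_{i=1}^kL_{y_i}(e).\]
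When the product of brackets is expanded, the coefficient of $Z^\mu$ is a sum of terms each involving $|\mu|$ of the $y_i$. Thus \eqref{e-hermite} becomes an identity
\begin{equation}\label{e-shrink}
y_1\cdots y_k=\sum_{e\in S^\ell}\Pi_e(y)H_e(y),
\end{equation}
in which each $H_e$ has degree at most $k/s\le\delta k/2$.

\medskip\noindent\emph{Interpolating on typical inputs.}
For $1\le a\le A$, let $N_{e,a}(y)$ be the number of $i$ with $L_{y_i}(e)=a$. This is a function of degree at most $1$, and
\[\Pi_e(y)=\prod_{a=1}^Aa^{N_{e,a}(y)}.\]
Let $N_e=(N_{e,a})_{a\le A}$. Let $\E N_e$ be its mean for uniform $y$, and let $\overline N_e$ be the mean rounded down in each coordinate. Put $D=\lfloor\delta k/4\rfloor$, and call $y$ \emph{typical} if $\|N_e(y)-\overline N_e\|_1\le D$ for every $e\in S^\ell$.

We have $2D<m$. Apply Lemma \ref{l-ball} to the function $u\mapsto\prod_aa^{\overline N_{e,a}+u_a}$, which is well defined because each $a$ is invertible modulo $m$. Substituting $u=N_e(y)-\overline N_e$ in the resulting polynomial, we obtain a function of degree at most $2D\le\delta k/2$ that equals $\Pi_e(y)$ for all typical $y$. We insert these functions in \eqref{e-shrink}. This gives a function $P_0$ of degree at most $\delta k$ such that
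\[P_0(y)=y_1\cdots y_k\qquad\text{for all typical }y.\]

\medskip\noindent\emph{Most inputs are typical.}
Let $y$ be uniform. For fixed $e$ and $\sigma\in\{-1,1\}^A$, the quantity $\sum_a\sigma_aN_{e,a}(y)$ is a sum of $k$ independent variables with values $\pm1$. By Hoeffding's inequality, it exceeds its mean by more than $\delta k/8$ with probability at most $\exp(-\delta^2k/128)$. There are $s^\ell2^A\le4^A$ pairs $(e,\sigma)$. So, by \eqref{e-A}, outside an event of probability
\[4^A\exp(-\delta^2k/128)\le\exp(-\delta^2k/200)\]
we have $\|N_e(y)-\E N_e\|_1\le\delta k/8$ for every $e$. In that case, any $y'$ that agrees with $y$ outside the first coordinate satisfies
\[\|N_e(y')-\overline N_e\|_1\le\delta k/8+A+2\le\delta k/4\]
for every $e$. The left-hand side is an integer, so every such $y'$ is typical.

\medskip\noindent\emph{Arbitrary inputs.}
Choose $r_1,\dots,r_k\in\F_m^*$ uniformly and independently, and let
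\[P(x)=(r_1\cdots r_k)^{-1}P_0(r_1x_1,\dots,r_kx_k).\]
This has degree at most $\delta k$. For fixed $x_2,\dots,x_k$, the tuple $(r_1,r_2x_2,\dots,r_kx_k)$ is uniform. So with probability at least $1-\exp(-\delta^2k/200)$, the tuple $(r_1x_1,\dots,r_kx_k)$ is typical for all $x_1$. When this happens, $P(x)=x_1\cdots x_k$ for all $x_1$.
\end{proof}

\section{Miscellaneous results}\label{s-misc}

We first recall why the number of parties in our theorems has the right order of magnitude. These lower bounds are standard \cite{BNS92,CT93,Raz00}. For $f:X_1\times\dots\times X_k\to\zo$, the $2^k$th power of the box norm of $(-1)^f$ is
\[\beta(f)=\E_{x^0,x^1}\prod_{\omega\in\zo^k}(-1)^{f(x_1^{\omega_1},\dots,x_k^{\omega_k})}\ge0.\]
If $f$ has a deterministic $c$-bit protocol, then $1\le2^c\beta(f)^{1/2^k}$; see \cite[Corollary 3.11]{VW08}.

For a random function on $(\zo^n)^k$, the mean of $\beta(f)$ is at most the probability that $x_i^0=x_i^1$ for some $i$, which is at most $k2^{-n}$. So at least half of all functions have $\beta(f)\le2k2^{-n}$. This property can be tested in time $2^{O(nk)}$, and it implies that $c\ge(n-\log(2k))/2^k$. For $k\le(1-2\eps)\log n$, it is therefore a natural proof against protocols with $n^\eps$ bits.

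For $f=\Tr(x_1\cdots x_k)$ over $\F_{2^n}$, we have
\[\beta(f)=\E(-1)^{\Tr\prod_i(x_i^0-x_i^1)}\le k2^{-n},\]
and so $c\ge(n-\log k)/2^k$. Up to an additive constant, the same bound holds for the field trace of the top-left entry of an interleaved product over $\SL(2,2^n)$. Indeed, two bits reveal whether some $x_i$ is zero. If none is, take $a_{i1}=\mathrm{diag}(x_i,x_i^{-1})$, and let all other $a_{ij}$ be the identity. On the other hand, Lemma \ref{l-approx} computes this bit exactly, because a character of $\F_{2^n}$ takes only the values $0$ and $1/2$. Hence, for every fixed $t$, this bit of the interleaved product costs $n^{1-o(1)}$ bits when $k=o(\log n)$, and $O(\log n\log\log n)$ bits when $k$ is at least a suitable multiple of $\log n$.

Finally we turn to long products. The multiplexing technique studied by Aharoni and Kushilevitz \cite{AK14} saves a factor of about $k$ over any group.

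\begin{claim}
For any finite group $G$ and any $k\ge2$, the interleaved product can be computed deterministically with $(\lceil t/(k-1)\rceil+k-1)\lceil\log|G|\rceil$ bits.
\end{claim}

\begin{proof}
Split $\{1,\dots,t\}$ into consecutive intervals $I_1,\dots,I_{k-1}$ of length at most $\lceil t/(k-1)\rceil$. Encode $(a_{ij})_{j\in I_i}$ as a bit string $u_i$, padding all these strings to the same length. Party $k$ announces $u_1\oplus\dots\oplus u_{k-1}$. Each party $i<k$ sees all the strings but $u_i$, so it recovers $u_i$. It then announces $\prod_{j\in I_i}a_{1j}\cdots a_{kj}$.
\end{proof}

So for long products a lower bound of $\Omega(t\log|G|)$ cannot hold uniformly in $k$. It is consistent with our results that $t/k^{O(1)}$ bits are needed over a fixed non-abelian simple group. Under Assumption \ref{a-rlwe}, Theorem \ref{t-natural} shows that a proof of this could not be natural.

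\end{document}
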